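\documentclass{amsart}

\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}[Cor]{Proposition}
\newtheorem{Lem}[Cor]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Cor]{Definition}
\newtheorem{Rem}[Cor]{Remark}

\renewcommand\ge{\geqslant}
\renewcommand\le{\leqslant}
\newcommand\C{\mathbb C}
\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\cA{\mathcal A}
\newcommand\cM{\mathcal M}
\DeclareMathOperator\mult{mult}
\DeclareMathOperator\Div{div}

\begin{document}

\title{Multiplicities of curves in transcendental abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Does the geometric genus $g$ of a curve in a complex abelian variety bound
the multiplicities of its singular points? The best general estimate, due to
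Dolce and Zucconi, grows like a power of the logarithm of the degree of the
curve.

We remove the dependence on the degree for every curve whose normalization
cannot be defined over a number field. The bound is explicit, and it holds
for the sum of the multiplicities over a whole coset of the torsion subgroup.
For abelian surfaces not definable over a number field this answers the
question completely: the bound is $28(g-1)$, and linear growth is best
possible. We also bound the torsion packets of a non-isotrivial curve in
characteristic zero by $26(g-1)$. For curves defined over number fields the
question remains open.
\end{abstract}

\maketitle

\section{Introduction}

In the projective plane the geometric genus of a curve says nothing about its
singularities: a rational curve of degree $d$ can have a point of
multiplicity $d-1$. An abelian variety is more restrictive. Its invariant
one-forms pull back to holomorphic forms on the normalization of a curve, and
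these have only $2g-2$ zeros. Hence the genus bounds the multiplicity of each
single branch.

This argument does not limit the number of branches through a point. Such
branches correspond to the points of a curve lying on one coset of an
algebraic subgroup of its Jacobian. The subgroup has codimension at least
two, so few such points are expected. But the degree of the subgroup is
unbounded, and estimates of B\'ezout type grow with it.

We bound the number of branches in terms of the genus alone, for all curves
with transcendental moduli. The subgroup is replaced by linear differential
equations satisfied by its periods. The degree affects the coefficients of
these equations, but their order is bounded by the genus, and only the order
enters the count.

\subsection{Curves in abelian varieties}

Let $A$ be a complex abelian variety and $C\subset A$ a reduced irreducible
curve, with normalization $f\colon X\to C$. Throughout, $g$ is the genus of
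$X$, and we assume $g\ge2$. Let $a$ be the dimension of the abelian
subvariety generated by $C-C$. Then $2\le a\le g$. We say that $C$
\emph{generates} $A$ if $a=\dim A$.

\begin{Def}
The \emph{torsion multiplicity} of $C$ is
\[
  \cM(C)=\sup_{Q\in A}\ \sum_{P\in Q+A_{\mathrm{tors}}}\mult_P C .
\]
\end{Def}

In particular $\mult_PC\le\cM(C)$ for every point $P$. If $C=X$ is embedded
in its Jacobian $J(X)$, its intersections with the torsion cosets are called
\emph{torsion packets}, and $\cM(C)$ is the largest size of a packet.

\begin{Def}
A smooth projective curve or an abelian variety over $\C$ is
\emph{transcendental} if it has no model over $\Qb$. An abelian variety of
dimension at least two is \emph{generic} if, for some polarization, its
moduli point lies on no proper subvariety of the moduli space defined over
$\Qb$.
\end{Def}

All but countably many curves and abelian varieties are transcendental. A
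generic abelian variety is transcendental and simple.

\begin{Rem}\label{rem:transc}
If $C$ generates a transcendental abelian variety $A$, then $X$ is
transcendental. Indeed, $A$ is the quotient of $J(X)$ by an algebraic
subgroup. If $X$ is defined over $\Qb$ then so is this subgroup, because its
torsion points are Zariski dense in it.
\end{Rem}

\subsection{Historical sketch}

Let $N$ be the degree of $C$ with respect to a polarization of $A$.
Intersecting with a divisor gives $\mult_PC\le 2N$. Noguchi and Winkelmann
\cite{NW} bounded the order of contact of a single branch with an ample
divisor, independently of $N$. A theorem of Yamanoi implies, for a fixed
polarized variety and every $\varepsilon>0$, that
$\mult_PC\le\varepsilon N+O_\varepsilon(g)$; see \cite[\S2.3]{DZ}. For genus
two curves in the primitive linear system of a general abelian surface,
Knutsen and Lelli-Chiesa \cite{KL} determined the possible singularities.

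Recently Dolce and Zucconi \cite{DZ} proved, uniformly in $A$, the two
estimates
\[
  \mult_PC\le k(g)(1+\log N)^{\alpha(g)},\qquad
  (\mult_PC)^3\le\tfrac{243}{2}N^2(g-1).
\]
The first uses o-minimal point counting, and the constants $k(g),\alpha(g)$
are not specified. Both estimates grow with $N$. We refer to their paper for
further history.

A second line of work concerns a curve in its own Jacobian. Raynaud \cite{R}
proved that torsion packets are finite, and K\"uhne \cite{K} bounded their
size in terms of $g$. As noted in \cite{DZ}, this bounds $\mult_PC$ in terms
of $g$ when $a=g$. For non-isotrivial curves over one-variable function
fields of any characteristic, Looper, Silberman and Wilms \cite{LSW} obtained
the explicit bound $16g^2+32g+124$ for torsion packets.

The use of Picard--Fuchs operators to detect torsion sections is due to Manin
\cite{M}. Buium \cite{B1,B2} proved finiteness of the intersection of a curve
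with the kernel of such operators, and obtained effective bounds by counting
in jet spaces. His method was developed by Hrushovski and Pillay \cite{HP}
and by Binyamini \cite{Bi}. These bounds either concern the Jacobian or depend
on the degrees of the varieties involved. We follow the strategy of Manin and
Buium. What is new is an elimination carried out with pluricanonical forms on
$X$, which uses no polarization of $A$.

\subsection{Statement of the result}

\begin{Thm}\label{thm:main}
If $X$ is transcendental, then
\[
  \cM(C)\le\max\bigl\{\,28(g-1),\ 16(g-1)+4a(g-a)\,\bigr\}.
\]
If $A$ is generic, of any dimension, then $\cM(C)\le28(g-1)$.
\end{Thm}

The first bound equals $28(g-1)$ when $a\le3$ or $a\ge g-3$, and it is always
less than $g^2+28g$. For Jacobians the proof gives slightly more.

\begin{Thm}\label{thm:packets}
A torsion packet on a transcendental curve of genus $g\ge2$ has at most
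$26(g-1)$ points.
\end{Thm}

By embedding a finitely generated field of definition in $\C$, one obtains
the same bound for non-isotrivial curves over function fields of
characteristic zero. The order of growth is optimal, since the $2g+2$
Weierstrass points of a hyperelliptic curve lie in one packet.

\begin{Rem}
Theorem~\ref{thm:main} falls short of a bound for all curves. The proof
differentiates with respect to a modulus of $X$, and gives nothing when $X$
is defined over $\Qb$. In that case we do not improve on \cite{DZ}.
\end{Rem}

\begin{Rem}
By \cite[Proposition~2.6]{DZ}, the local $\delta$-invariant satisfies
\[
  \delta_P(C)\le\binom{\mult_PC}{2}+(2g-3)(6g-7)\,\#f^{-1}(P).
\]
So for transcendental $X$, the sum of the $\delta$-invariants over a torsion
coset is also bounded in terms of $g$.
\end{Rem}

\subsection{Application: abelian surfaces}

\begin{Thm}\label{thm:surface}
Let $A$ be a transcendental abelian surface.
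\begin{enumerate}
\item Every curve $C\subset A$ of geometric genus $g\ge2$ has
$\cM(C)\le28(g-1)$.
\item For infinitely many $g$, some curve of geometric genus $g$ in $A$ has a
point of multiplicity at least $g-2$.
\item Let $S$ be the blow-up of $A$ at any finite set of torsion points. Every
irreducible curve $C'\subset S$ of geometric genus $g\ge2$ satisfies
$K_S\cdot C'\le28(g-1)$ and $C'\cdot C'\ge-26(g-1)$.
\end{enumerate}
\end{Thm}

\begin{proof}
A curve of genus at least two generates $A$, so (1) follows from
Remark~\ref{rem:transc} and Theorem~\ref{thm:main}. In (3), the number
$K_S\cdot C'$ is the sum of the multiplicities of the image of $C'$ at the
blown-up points. The first inequality thus follows from (1), and the second
from adjunction.

For (2), take a very ample line bundle $H$ with $H^2=2n$. Smooth members of
$|H|$ have genus $g=n+1$, and $\dim|H|=g-2$. Only finitely many translations
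preserve $H$. Since $H$ is very ample, each nonzero one acts non-trivially on
$|H|$. So there is a dense open set $U\subset|H|$ of smooth irreducible
curves that are preserved by no nonzero translation.

Any $g-2$ points of $A$ lie on a member of $|H|$. The tuples lying on a member
outside $U$ form a set of dimension less than $2(g-2)$ in $A^{g-2}$. Torsion
points are Zariski dense, so some $X\in U$ contains $g-2$ distinct torsion
points. Let $m$ be a positive integer killing them. Multiplication by $m$ is
birational on $X$, because $X$ has trivial stabilizer. The image has genus $g$
and at least $g-2$ branches at the origin.
\end{proof}

\section{Background}

\subsection{Families and the abelian logarithm}

Let $T$ be a disc with coordinate $t$. By \emph{shrinking} $T$ we mean
replacing it with a smaller disc, possibly with a different center.

\begin{Def}\label{def:family}
A \emph{moving family} consists of a smooth holomorphic family $\cX\to T$ of
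compact connected curves $X_t$ of genus $g\ge2$, a holomorphic family
$\cA\to T$ of abelian varieties $A_t$ of dimension $a\ge2$, and a holomorphic
map $F\colon\cX\to\cA$ over $T$, such that:
\begin{enumerate}
\item[(i)] each $X_t$ is mapped birationally onto a curve $C_t$ that generates
$A_t$;
\item[(ii)] the map from $T$ to the moduli space of curves is not constant.
\end{enumerate}
A holomorphic section $x\colon T\to\cX$ is a \emph{torsion section} if
$nF(x(t))\equiv0$ for some $n\ge1$.
\end{Def}

Both conditions survive shrinking. Write $A_t=\C^a/\Lambda_t$, where the
lattice is generated by $2a$ holomorphic maps $T\to\C^a$. Their integer
combinations are called \emph{periods}. Let $V$ be the complex vector space of
maps $T\to\C^a$ spanned by the periods, so that $\dim V\le2a$.

The map $F$ lifts to a multivalued holomorphic map $u\colon\cX\to\C^a$, whose
branches differ by periods. For a torsion section $x$, the function $u(x(t))$
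is a rational multiple of a period. Hence
\begin{equation}\label{eq:torsion}
  u\circ x\in V.
\end{equation}

We use local coordinates $(z,t)$ on $\cX$, and denote the relative canonical
bundle by $\omega$. A holomorphic row vector $\ell(t)$ gives a section
$\ell u_z\,dz$ of $\omega$. By (i), the resulting linear map
\begin{equation}\label{eq:forms}
  (\C^a)^*\to H^0(X_t,\omega)
\end{equation}
is injective for every $t$.

\subsection{Picard--Fuchs relations}

A \emph{relation of order $k$} is an operator
\[
  L=\ell_k(t)\partial_t^k+\dots+\ell_1(t)\partial_t+\ell_0(t)
\]
that annihilates $V$, where the $\ell_j$ are row vectors. We call $\ell_k$ its
\emph{symbol}, and we allow it to vanish.

Let $\rho_k$ be the rank, for general $t$, of the jet map
\[
  j^k_t\colon V\to\C^{a(k+1)},\qquad
  v\mapsto\bigl(v(t),v'(t),\dots,v^{(k)}(t)\bigr).
\]
Then $\rho_0=a$, since $\Lambda_t$ spans $\C^a$. For $k\ge1$ put
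$a_k=\rho_k-\rho_{k-1}$.

\begin{Lem}\label{lem:ranks}
Let $k\ge1$.
\begin{enumerate}
\item The symbols of the relations of order $k$ form a space of rank $a-a_k$.
\item We have $a_1\ge a_2\ge\cdots$ and $\sum_j a_j\le a$. In particular
$ka_k\le a$ and $a_{a+1}=0$.
\item If $a_k=0$, then $j_t^{k-1}$ is injective for general $t$.
\end{enumerate}
\end{Lem}

\begin{proof}
Over the field of meromorphic functions on $T$, the relations of order $k$
form a space of dimension $a(k+1)-\rho_k$. Those with zero symbol are the
relations of order $k-1$, which proves (1). If $L$ is a relation then so is
$\partial_t\circ L$, with the same symbol. Hence $a_{k+1}\le a_k$. The
elements of $V$ are analytic, so $\rho_j=\dim V\le2a$ for large $j$. This
gives (2) and (3).
\end{proof}

From now on $T$ is shrunk so that $j^k_t$ has constant rank for $k\le a+1$.
The relations of each such order then form a holomorphic vector bundle, and we
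consider only relations with holomorphic coefficients.

\section{Structure of the proof}

\subsection{Relations along a flow}

By \eqref{eq:torsion}, a torsion section $z=z(t)$ satisfies the differential
equation $L\bigl(u(z(t),t)\bigr)=0$ for every relation $L$. We use some of
these equations to express $z'$ as a function of $(z,t)$ with at most two
values. We then substitute this expression into the remaining equations.

\begin{Def}
A \emph{flow} on a moving family is a pair $(\cY,D)$. Here $\cY\to T$ is a
smooth family of compact connected curves $Y_t$ with a finite map $\cY\to\cX$
over $T$, and $D$ is a meromorphic vector field on $\cY$ with $Dt=1$. For a
relation $L=\sum\ell_j\partial_t^j$ we put
\[
  L_Du=\sum_j\ell_j(t)\,D^ju .
\]
\end{Def}

If $u$ is changed by a period $\lambda$, then $L_Du$ changes by $L\lambda=0$.
So $L_Du$ is a single-valued meromorphic function on $\cY$. It vanishes along
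every torsion section that is an integral curve of $D$. To use this we must
know that these functions are not all zero.

\begin{Prop}\label{prop:nonzero}
Let $(\cY,D)$ be a flow on a moving family, and let $1\le k\le a+1$ satisfy
$a_k=0$. Then $L_Du\not\equiv0$ for some relation $L$ of order $k$.
\end{Prop}

We prove this in \S\ref{sec:nondeg}. In \S\ref{sec:elim} we deduce the
following two counts. They differ according to whether a nonzero relation of
order one exists.

\begin{Prop}\label{prop:first}
A moving family with $a_1<a$ has at most $14(g-1)+4a(g-a)$ pairwise disjoint
torsion sections.
\end{Prop}

\begin{Prop}\label{prop:second}
A moving family with $a_1=a$ has at most $26(g-1)$ pairwise disjoint torsion
sections.
\end{Prop}

\subsection{Reduction to a moving family}

We now derive the main results from these two propositions.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:packets}]
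Let $x_1,\dots,x_r\in X$ be distinct points whose images lie in one torsion
coset. Translate $C$ so that $f(x_1)=0$, and replace $A$ with the abelian
subvariety generated by $C$. Then $\dim A=a$ and every $f(x_i)$ is torsion.

The data $(X,A,f,x_1,\dots,x_r)$ are defined over a finitely generated
$\Qb$-algebra $R\subset\C$. Put $B=\operatorname{Spec}R$. After localizing $R$
we may assume that $B$ is smooth and that the data extend over $B$. We obtain
a smooth projective curve, an abelian scheme, a morphism between them, and $r$
disjoint sections with torsion images. Condition (i) of
Definition~\ref{def:family} holds at the generic point of $B$, hence
everywhere after a further localization.

The map from $B$ to the moduli space of curves is not constant. Otherwise $X$
would be isomorphic to the fiber over a point of $B(\Qb)$. Restricting to a
small disc in $B(\C)$, through a general point and in a general direction, we
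get a moving family with $r$ disjoint torsion sections. By
Propositions~\ref{prop:first} and~\ref{prop:second},
\begin{equation}\label{eq:r}
  r\le\max\{26(g-1),\ 14(g-1)+4a(g-a)\}.
\end{equation}
For $A=J(X)$ we have $a=g$, and this is Theorem~\ref{thm:packets}.

Suppose that $A$ is generic. Then $A$ is simple, so $C$ generates it and $X$
is transcendental. Include the polarization in the data above. The map from
$B$ to the moduli space of polarized abelian varieties is then dominant, so
the local period map to the Siegel space is a submersion at a general point.
Along a general disc the period matrix is therefore $(E,\tau(t))$, with $E$
constant and invertible and $\det\tau'\ne0$. Thus $\rho_1=2a$, that is,
$a_1=a$. Proposition~\ref{prop:second} gives $r\le26(g-1)$.

It remains to pass from branches to multiplicities, as in
\cite[Lemma~2.4]{DZ}. Let $m_x$ be the multiplicity of the branch of $C$ at
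$x\in X$, so that $\mult_PC=\sum_{f(x)=P}m_x$. The pullback of an invariant
one-form vanishes at $x$ to order at least $m_x-1$. Some such pullback is
nonzero, so $\sum_{x\in X}(m_x-1)\le2g-2$. Hence
$\sum_im_{x_i}\le r+2(g-1)$. With \eqref{eq:r}, or with $r\le 26(g-1)$ in the
generic case, this proves Theorem~\ref{thm:main}.
\end{proof}

\section{Excluding degenerate flows}\label{sec:nondeg}

Proposition~\ref{prop:nonzero} is a form, for curves, of the finiteness
theorem underlying Buium's method \cite{B1}. We give a direct proof. We show
that if all relations hold along a flow, then the curves $C_t$ come from one
fixed curve.

\begin{proof}[Proof of Proposition~\ref{prop:nonzero}]
Suppose that $L_Du\equiv0$ for every relation of order $k$. Wherever $D$ is
holomorphic, the vector $(u,Du,\dots,D^ku)$ then lies in the image of $j^k_t$.
By Lemma~\ref{lem:ranks} the maps $j^{k-1}_t$ and $j^k_t$ are injective. Fix a
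basis $v_i$ of $V$. There are unique multivalued meromorphic functions
$\gamma_i$ on $\cY$ such that
\begin{equation}\label{eq:gamma}
  D^ju=\sum_i\gamma_i\,v_i^{(j)}(t),\qquad 0\le j\le k .
\end{equation}
Changing $u$ by a period adds constants to the $\gamma_i$. So the one-forms
$d\gamma_i$ are single-valued and meromorphic on $\cY$.

Apply $D$ to the $j$-th equation in \eqref{eq:gamma} and subtract the next
one. This gives $\sum_i(D\gamma_i)v_i^{(j)}(t)=0$ for $j\le k-1$. Since
$j^{k-1}_t$ is injective, $D\gamma_i=0$ for all $i$.

Near a general point of $\cY$ choose coordinates $(c,t)$, ranging over a
product of discs, in which $D=\partial_t$. There each $\gamma_i$ is a
holomorphic function of $c$ alone, and
\begin{equation}\label{eq:separate}
  u(c,t)=\sum_i\gamma_i(c)\,v_i(t).
\end{equation}
For the rest of the proof $t$ ranges over this smaller disc. Restriction
embeds each function field $\C(Y_t)$ in the field of meromorphic functions of
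$c$.

Number the basis so that $\gamma_1$ is not constant, and put
$\partial=d/d\gamma_1$. Let $K$ be the field generated over $\C$ by all
$\partial^j\gamma_i$ with $j\ge1$. It does not depend on $t$. Each $d\gamma_i$
restricts to a meromorphic one-form on $Y_t$, so $K\subset\C(Y_t)$ for every
$t$. Moreover $K\ne\C$. Otherwise, by \eqref{eq:separate}, all components of
$du|_{Y_t}$ would be constant multiples of $d\gamma_1$, whereas
\eqref{eq:forms} is injective and $a\ge2$.

Thus $K$ is the function field of a fixed smooth projective curve $\Gamma$,
and we have non-constant maps $\pi_t\colon Y_t\to\Gamma$. For a non-constant
$h\in K$ we have $d\gamma_i=(\partial\gamma_i/\partial h)\,dh$, so each
$d\gamma_i$ is pulled back from $\Gamma$. By \eqref{eq:separate}, the
components of $du|_{Y_t}$ are pullbacks of meromorphic forms on $\Gamma$.
These forms are holomorphic, because their pullbacks are.

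Consider the induced homomorphisms $\varphi\colon J(Y_t)\to A_t$ and
$\nu\colon J(Y_t)\to J(\Gamma)$. Both are surjective. We have shown that every
invariant form pulled back by $\varphi$ is also a pullback by $\nu$. Hence
$\varphi$ kills the identity component of $\ker\nu$. It follows that
$n\varphi=\psi\circ\nu$ for some $n\ge1$ and some surjective homomorphism
$\psi\colon J(\Gamma)\to A_t$. Writing $\iota\colon\Gamma\to J(\Gamma)$ for a
fixed Abel map, we conclude that $C_t$ is a translate of a component of
\[
  [n]^{-1}\bigl(\psi(\iota(\Gamma))\bigr).
\]

The abelian variety $J(\Gamma)$ has only countably many algebraic subgroups.
So there are countably many triples $(A_t,\psi,n)$ up to isomorphism, and the
normalizations $X_t$ fall into countably many isomorphism classes. But a
non-constant holomorphic map from a disc to the moduli space has discrete
fibers, hence uncountable image. This contradicts condition (ii) of
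Definition~\ref{def:family}.
\end{proof}

\section{Eliminating the derivatives}\label{sec:elim}

\subsection{Poles along a single-valued flow}

Let $D=\partial_t+p\,\partial_z$ be a flow with $\cY=\cX$, and let $Z$ be its
polar divisor. After shrinking $T$, the support of $Z$ is a disjoint union of
sections. We may also assume that each of them is given locally by $z=0$, with
\[
  p=z^{-m}\cdot(\text{unit}),
\]
where $m\ge1$ is its multiplicity in $Z$. We write $\deg Z$ for the degree of
$Z$ on a fiber.

\begin{Lem}\label{lem:poles}
Let $L$ be a relation of order $k\ge1$ with symbol $\ell$.
\begin{enumerate}
\item The polar divisor of $L_Du$ is at most $(2k-1)Z$.
\item If $L_Du\equiv0$, then $\ell u_z\,dz$ is a section of $\omega(-Z)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Away from $Z$ the function $L_Du$ is holomorphic. We compute orders along a
component $z=0$ of $Z$. The field $D$ lowers the order of any function by at
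most $m+1$. It lowers the order of a function with a pole by exactly $m+1$.

The function $Du$ has a pole of order at most $m$. Hence for $j\ge1$ the pole
of $D^ju$ has order at most $m+(j-1)(m+1)\le(2j-1)m$. This proves (1).

For (2), put $\phi=\ell u$ and suppose that $\phi_z$ has order less than $m$.
Then $D\phi=\phi_t+p\phi_z$ has a pole. So $D^k\phi$ has a pole of order
greater than $(k-1)(m+1)$. The difference $L_Du-D^k\phi$ is a combination of
the $D^ju$ with $j<k$, with holomorphic coefficients. Its pole has order at
most $(k-1)(m+1)$. Therefore $L_Du\not\equiv0$.
\end{proof}

\subsection{Families with a relation of order one}

Here a relation of high order may be needed. Clifford's theorem compensates by
limiting the poles of the flow.

\begin{proof}[Proof of Proposition~\ref{prop:first}]
Let $r$ disjoint torsion sections be given. Since $a_1<a$, there is a relation
$\ell_1\partial_t+\ell_0$ with $\ell_1\not\equiv0$. Shrink $T$ so that
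$\ell_1$ vanishes nowhere. The one-form
\[
  \theta=\ell_1\,du+\ell_0u\,dt=s\,dz+\tilde s\,dt
\]
is single-valued and holomorphic on $\cX$. By \eqref{eq:torsion} it pulls back
to zero on each torsion section. By \eqref{eq:forms} its restriction $s\,dz$
to each fiber is nonzero. The kernel of $\theta$ defines a flow
\[
  D=\partial_t-(\tilde s/s)\,\partial_z
\]
with $Z\le\Div(s)$. In particular $\deg Z\le2g-2$.

At most $2g-2$ of our sections lie in $\{s=0\}$. The others are integral
curves of $D$.

Let $k\ge1$ be the least order of a relation $L$ with $G=L_Du\not\equiv0$. By
Lemma~\ref{lem:ranks} and Proposition~\ref{prop:nonzero}, it exists and
$k\le a+1$. On a general fiber $G$ is a nonzero meromorphic function, so it
has as many zeros as poles. Lemma~\ref{lem:poles}(1) gives
\begin{equation}\label{eq:count}
  r\le 2g-2+(2k-1)\deg Z .
\end{equation}
If $k=1$ then $r\le4(g-1)$ and we are done.

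Suppose $k\ge2$. By the minimality of $k$ and Lemma~\ref{lem:poles}(2), the
symbols of all relations of order $k-1$ give sections of $\omega(-Z)$. By
Lemma~\ref{lem:ranks}(1) and \eqref{eq:forms},
\[
  h^0\bigl(X_t,\omega(-Z)\bigr)\ge a-a_{k-1}.
\]
Both $Z$ and $\Div(s)-Z$ are effective, so Clifford's theorem gives
$h^0(X_t,\omega(-Z))\le g-\frac12\deg Z$. Hence
\[
  \deg Z\le2(g-a)+2a_{k-1}.
\]
We have $2k-1\le2a+1$. By Lemma~\ref{lem:ranks}(2) we also have
$(2k-1)a_{k-1}\le3(k-1)a_{k-1}\le3a$. Therefore
\[
  (2k-1)\deg Z\le2(2a+1)(g-a)+6a\le4a(g-a)+6g .
\]
Substituting in \eqref{eq:count} and using $8g-2\le14(g-1)$ for $g\ge2$
completes the proof.
\end{proof}

\subsection{Families without a relation of order one}

\begin{proof}[Proof of Proposition~\ref{prop:second}]
Since $a_1=a$, Lemma~\ref{lem:ranks} gives $a_2=0$. The relations of order two
are spanned by the rows of an operator
\[
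  \mathbf L=\partial_t^2+P(t)\partial_t+Q(t),
\]
where $P$ and $Q$ are $a\times a$ matrices. For a local section $z=z(t)$ put
$p=z'$ and $w=z''$. Then
\[
  \mathbf L\bigl(u(z(t),t)\bigr)=\alpha w+q(p),
\]
where
\[
  \alpha=u_z,\qquad
  q(p)=u_{zz}\,p^2+(2u_{zt}+Pu_z)\,p+(u_{tt}+Pu_t+Qu).
\]
The coefficients are holomorphic vectors that do not depend on the branch of
$u$. Every torsion section satisfies
\begin{equation}\label{eq:ode}
  \alpha w+q(p)=0 .
\end{equation}

Eliminate $w$ from the first two components of \eqref{eq:ode}. Every torsion
section then satisfies $\sigma=0$, where
\[
  \sigma(z,t,p)=\alpha_1\,q_2(p)-\alpha_2\,q_1(p).
\]
This is a quadratic polynomial in $p$. Its leading coefficient is the
Wronskian $W=\alpha_1\partial_z\alpha_2-\alpha_2\partial_z\alpha_1$, which by
\eqref{eq:forms} does not vanish identically on any fiber. Let $\Delta$ be the
discriminant of $\sigma$.

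Consider another coordinate $\hat z(z,t)$, and put $J=\hat z_z$. Then
$\alpha=J\hat\alpha$ and $\hat p=Jp+\hat z_t$, while the vector
$\alpha w+q(p)$ does not depend on the coordinate. Hence
\[
  \sigma(p)=J\hat\sigma(\hat p),\qquad
  \sigma_p=J^2\hat\sigma_{\hat p},\qquad
  W=J^3\hat W,\qquad \Delta=J^4\hat\Delta .
\]
So $W$ and $\Delta$ are holomorphic sections of $\omega^3$ and $\omega^4$. For
a root $p$ of $\sigma$, the vector field $\partial_t+p\,\partial_z$ does not
depend on the coordinate. Let $r$ disjoint torsion sections be given.

\medskip\noindent\emph{Case $\Delta\equiv0$.} The double root of $\sigma$
defines a flow $D$ on $\cX$ with $Z\le\Div(W)$. At most $3(2g-2)$ of our
sections lie in $\{W=0\}$, and the others are integral curves of $D$. By
Proposition~\ref{prop:nonzero}, some relation $L$ of order two has
$L_Du\not\equiv0$. By Lemma~\ref{lem:poles}(1), this function has at most
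$3\deg Z\le9(2g-2)$ zeros on a general fiber. Hence $r\le24(g-1)$.

\medskip\noindent\emph{Case $\Delta\not\equiv0$.} Shrink $T$ so that the zero
set of $\Delta$ is a disjoint union of sections. Normalize the double cover
$y^2=\Delta$ in the total space of $\omega^2$. The result has one or two
components $\cY$, each a smooth family of compact connected curves. On each of
them the equation $\sigma_p(p)=y$ selects a root $p$ of $\sigma$, and hence a
flow $D$.

For a constant row vector $e$ put $G=(e\mathbf L)_Du$. By
Proposition~\ref{prop:nonzero}, the vectors $e$ for which $G$ vanishes
identically on a given component form a proper subspace. Choose $e$ outside
these subspaces.

Differentiating $\sigma(z,t,p)=0$ along $D$ gives
$Dp=-(\sigma_t+p\sigma_z)/\sigma_p$. Therefore
\[
  G=(e\alpha)\,Dp+e\,q(p)=-\frac{\kappa(p)}{\sigma_p(p)},
  \qquad\text{where}\quad
  \kappa=(e\alpha)(\sigma_t+p\,\sigma_z)-(e\,q)\,\sigma_p .
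\]
Here $\kappa$ is a polynomial in $p$ of degree at most three, with holomorphic
coefficients.

Let $\mathcal R$ be the Sylvester resultant of $\sigma$ and $\kappa$, regarded
as polynomials of degrees two and three. It is a polynomial in their
coefficients, so it is holomorphic. Let $p_1,p_2$ be the roots of $\sigma$,
and $G_1,G_2$ the corresponding values of $G$. Since
$\sigma_p(p_1)\sigma_p(p_2)=-\Delta$, we have
\[
  \mathcal R=W^3\kappa(p_1)\kappa(p_2)=-W^3\,\Delta\,G_1G_2 .
\]
The product $G_1G_2$ is a nonzero meromorphic function on $\cX$. Thus
$\mathcal R$ is a nonzero holomorphic section of $\omega^{13}$.

Along a torsion section we have $\sigma=0$, and differentiating gives
$\sigma_t+p\sigma_z=-w\sigma_p$. Together with \eqref{eq:ode} this yields
\[
  \kappa=-e\bigl(\alpha w+q(p)\bigr)\sigma_p=0 .
\]
So $\sigma$ and $\kappa$ have a common root at every point of the section, and
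$\mathcal R$ vanishes there. On a fiber where $\mathcal R$ is not identically
zero it has $13(2g-2)$ zeros, counted with multiplicity. Hence $r\le26(g-1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bi} G.~Binyamini, \emph{Bezout-type theorems for differential
fields}, Compos. Math. \textbf{153} (2017), 867--888.

\bibitem{B1} A.~Buium, \emph{Intersections in jet spaces and a conjecture of
S.~Lang}, Ann. of Math. (2) \textbf{136} (1992), 557--567.

\bibitem{B2} A.~Buium, \emph{Effective bound for the geometric Lang
conjecture}, Duke Math. J. \textbf{71} (1993), 475--499.

\bibitem{DZ} P.~Dolce and F.~Zucconi, \emph{Uniform bounds for singularities
of curves in abelian varieties}, arXiv:2612.13526.

\bibitem{HP} E.~Hrushovski and A.~Pillay, \emph{Effective bounds for the
number of transcendental points on subvarieties of semi-abelian varieties},
Amer. J. Math. \textbf{122} (2000), 439--450.

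\bibitem{KL} A.~L.~Knutsen and M.~Lelli-Chiesa, \emph{Genus two curves on
abelian surfaces}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{55} (2022).

\bibitem{K} L.~K\"uhne, \emph{Equidistribution in families of abelian
varieties and uniformity}, arXiv:2101.10272.

\bibitem{LSW} N.~Looper, J.~Silverman and R.~Wilms, \emph{A uniform
quantitative Manin--Mumford theorem for curves over function fields},
arXiv:2101.11593.

\bibitem{M} Yu.~I.~Manin, \emph{Rational points of algebraic curves over
function fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{27} (1963),
1395--1440.

\bibitem{NW} J.~Noguchi and J.~Winkelmann, \emph{Bounds for curves in abelian
varieties}, J. Reine Angew. Math. \textbf{572} (2004), 27--47.

\bibitem{R} M.~Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et
points de torsion}, Invent. Math. \textbf{71} (1983), 207--233.

\end{thebibliography}

\end{document}
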